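\documentclass[reqno]{amsart}
\usepackage{amscd,amssymb}
\usepackage{fullpage}

\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\newtheorem{Example}[equation]{Example}

\newcommand{\einfty}{E_{\infty}}
\newcommand{\hinfty}{H_{\infty}}
\newcommand{\musix}{MU\langle 6\rangle}
\newcommand{\moeight}{MO\langle 8\rangle}
\newcommand{\TMF}{\mathit{TMF}}
\newcommand{\LT}{\mathsf{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\psb}[1]{[\![#1]\!]}
\newcommand{\xra}[1]{\xrightarrow{#1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
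\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{$\hinfty$ maps out of Lubin--Tate and elliptic spectra are $\einfty$ maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Lambda$ be a Lubin--Tate spectrum, or more generally a spectrum
attached by Lurie's theorem to a locally universal $p$-divisible group
of any height. We show that every $\hinfty$ map from $\Lambda$ to a
$p$-complete, even periodic, Landweber exact $\einfty$ ring refines to
an $\einfty$ map, uniquely up to homotopy. The same method applies to
$\TMF$. It shows that the sigma orientation of a Landweber exact
$\einfty$ elliptic spectrum $E$ is $\hinfty$ if and only if the
elliptic curve is classified by an $\einfty$ map $\TMF\to E$, and that
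this map is then unique.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Ando, Hopkins and Strickland showed in \cite{AHS04} that an $\hinfty$
structure on a suitable even periodic ring spectrum equips its formal
group with a coherent family of isogenies, and that these isogenies can
be used to decide whether a map is $\hinfty$. Their application was to
the sigma orientation \cite{AHS01}
\[
   \sigma(E,C,t):\musix\to E
\]
of an elliptic spectrum, which they proved to be $\hinfty$ when $C$ is
the universal deformation of a supersingular curve. This was a step
toward the $\einfty$ map $\moeight\to\TMF$ later constructed in
\cite{AHR}.

In general an $\hinfty$ map need not come from an $\einfty$ map, and if
it does, it need not determine one \cite{JN}. In this paper we show
that neither failure occurs for maps out of the spectra attached to
universal families of $p$-divisible groups. Call an $\einfty$ ring
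\emph{exact} if it is even periodic and Landweber exact.

\begin{Theorem}[\ref{t-lurie-main}]\label{t-A}
Let $\Lambda$ be an $\einfty$ ring of Lurie type
(Definition~\ref{d-lurie}), of any height, and let $E$ be any
$p$-complete exact $\einfty$ ring. Then the forgetful map
\[
  \pi_0\Map_{\einfty}(\Lambda,E)\longrightarrow
  \{\hinfty\text{ maps }\Lambda\to E\}
\]
is a bijection.
\end{Theorem}

Rings of Lurie type include the Lubin--Tate spectra, and the values on
affine \'etale charts of the sheaves of topological automorphic forms
\cite{BL}.

When $\Lambda$ is a Lubin--Tate spectrum of height $n$ and $E$ is
$K(n)$-local, Theorem~\ref{t-A} follows from the theorem of Goerss,
Hopkins and Miller \cite{GH}, as extended by Lurie
\cite[Theorem 5.0.2]{Lu}. In that case the relevant cotangent complex
is zero. At the heights $h<n$ it is not, and there is a real
obstruction theory. Rezk \cite{Re2} expressed the $K(h)$-local
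obstruction groups as $\Ext$ groups over the ring of power operations,
and showed that they vanish above cohomological degree $h$. From this
bound Balderrama \cite{Ba} obtained existence of refinements for smooth
sources when $h\le2$, and uniqueness when $h=1$. The case $h=1$
underlies the constructions of \cite{Be,LN,HL}, and Senger \cite{Se}
has treated complex orientations in heights at most two. For larger $h$
the bound is too weak. We show that for our sources the obstruction
groups vanish above degree \emph{one}, whatever the height.

For elliptic spectra we obtain a converse to the result of
\cite{AHS04}, together with its $\einfty$ form.

\begin{Theorem}[\ref{t-sigma}]\label{t-B}
Let $(E,C,t)$ be an elliptic spectrum in which $E$ is an exact $\einfty$
ring. The following are equivalent.
\begin{enumerate}
\item The sigma orientation is an $\hinfty$ map.
\item For each prime $p$, the Frobenius lift on $\pi_0L_{K(1)}E$
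carries $(C,t)$ to its quotient by the canonical subgroup.
\item There is an $\einfty$ map $\TMF\to E$ classifying $(C,t)$.
\item The sigma orientation is the restriction of an $\einfty$ map
$\moeight\to E$.
\end{enumerate}
The map in \textup{(3)} is unique up to homotopy through $\einfty$ maps.
The conditions hold automatically if $\pi_0E/p$ is $v_1$-adically
separated for every $p$.
\end{Theorem}

Here is the plan. In Part~\ref{p-lift} we prove a lifting theorem
(Theorem~\ref{t-main}) for a class of $\einfty$ rings which we call
\emph{ordinary}. At height $h$, the $p$-torsion subgroup of the formal
group gives a power operation $\Psi$ which is a ring endomorphism.
Roughly, $\Lambda$ is ordinary if the derivative of $\Psi$ is $p$ times
an isomorphism in the directions which do not move the formal group.
The obstruction groups then take the form $\Ext_\Gamma(S,N)$, where
$\Gamma$ is the ring of additive power operations and $S$ is its unit
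module.

In Part~\ref{p-coh} we compute these groups. Over the Lubin--Tate ring
$O$, the operation $\Psi$ is central in $\Gamma$. Rigidity of isogenies
shows that the completion of $\Gamma/(\Psi-1)$ is the ring of \emph{all}
continuous additive endomorphisms of $O$. It follows that, modulo $p$,
the groups $\Ext_\Gamma(S,N)$ are computed by an Artin--Schreier complex
with two terms. This gives existence and uniqueness at each height. It
also controls the fundamental groups of the local mapping spaces well
enough to give uniqueness after the heights are glued together.

In Part~\ref{p-pdiv} we use the Kodaira--Spencer isomorphism to show
that rings of Lurie type are ordinary. Part~\ref{p-sigma} treats $\TMF$
and the sigma orientation. Throughout, the target is assumed to be
$\einfty$ and Landweber exact; we make no claim about other targets.

\section{Notation}

\subsection{Ring spectra}

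A ring spectrum $E$ is \emph{even periodic} if $\pi_{\mathrm{odd}}E=0$
and $\pi_2E$ contains a unit. We write $E_0=\pi_0E$, and $G_E$ for the
formal group. Until Part~\ref{p-sigma} we fix a prime $p$. We regard
the elements $v_i$ as lying in $E_0$, and put
$I_h=(p,v_1,\dots,v_{h-1})$.

For $h\ge1$, let $G_0$ be a formal group of height $h$ over $\F_p$ on
which $[p]$ is the $h$th power of Frobenius. We write $\LT=\LT_h$ for
the Lubin--Tate spectrum of $G_0$ over $k=\F_{p^h}$, and
\[
   O=\pi_0\LT=W(k)\psb{u_1,\dots,u_{h-1}},\qquad \m=I_h .
\]

\subsection{Completion}\label{s-completion}

When $h$ is understood we write $I$ for $I_h$. A module is
\emph{regular} if $p,v_1,\dots,v_{h-1}$ acts on it as a regular sequence
(the quotient may be zero). A module or complex is \emph{complete} if it
is derived $I$-complete. For regular modules this agrees with the
classical notion. A complete complex whose derived reduction modulo $I$
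vanishes is zero. Over a complete ring, a complete complex whose derived
reduction is a finite projective module in degree zero is itself such a
module.

If $M$ is a module over an exact $\einfty$ ring and $\pi_*M$ is even and
regular, then $L_{K(h)}M$ is even, and
$\pi_0L_{K(h)}M=(v_h^{-1}\pi_0M)^\wedge_I$; see \cite{HS}.

\part{Lifting $\hinfty$ maps}\label{p-lift}

\section{Power operations and ordinary ring spectra}

\subsection{The ring of power operations}\label{s-pow}

Let $A$ be a $K(h)$-local exact $\einfty$ ring, and put $S=\pi_0A$ and
$G=G_A$. We use the following results of Ando--Hopkins--Strickland,
Strickland and Rezk \cite{AHS04,St,Re1,Re2}.

\smallskip\noindent
(P1) The quotient $\OO_r$ of $A^0B\Sigma_{p^r}$ by the transfers from
proper partition subgroups is a finite projective $S$-algebra. It
classifies subgroups of $G$ of order $p^r$. For a $K(h)$-local $\einfty$
$A$-algebra $B$, the total power operation is a ring homomorphism
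\[
   t_r:\pi_0B\to\OO_r\otimes_S\pi_0B,
\]
natural for $\hinfty$ maps. Taking $B=A$ and $B=A^{\mathbb{C}P^\infty_+}$
identifies $t_r^*G$ with the quotient of $G$ by the universal subgroup.
If $A$ is a Lubin--Tate spectrum, then $t_r$ classifies this quotient,
made into a deformation so that the quotient map lifts the $r$th power
of Frobenius.

\smallskip\noindent
(P2) The kernel of the $r$th power of Frobenius is classified by a
surjection $\OO_r\to S/I$ whose kernel is nilpotent modulo $I$. Along
this map $t_r$ becomes $b\mapsto b^{p^r}$.

\smallskip\noindent
(P3) The sum $\Gamma=\bigoplus_r\Gamma_r$, where
$\Gamma_r=\Hom_S(\OO_r,S)$, is a ring, with product dual to composition
of isogenies. A left $\Gamma$-module is an $S$-module $N$ with
$t_r$-semilinear maps $N\to\OO_r\otimes_SN$ compatible with composition.
Such modules can be tensored over $S$. Examples are $\pi_0B$ and the
module of invariant differentials $\omega=\tilde A^0(S^2)$.

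\smallskip\noindent
(P4) Let $B$ be the free $K(h)$-local $\einfty$ $A$-algebra on a set $X$
of classes of degree zero, augmented by $X\mapsto0$.
\begin{enumerate}
\item[(a)] The ring $\pi_0B$ is the completion of a projective
$S$-module, and $\pi_0B/I$ is the symmetric algebra on a projective
$S/I$-module.
\item[(b)] A $\Gamma$-linear $S$-algebra map $\pi_0B\to S$ is determined
by its values on $X$. (This uses that $S$ is torsion-free.)
\item[(c)] Let $\Sigma^2B$ be the double suspension of $B$ in augmented
algebras. By periodicity it is again free on $X$ in degree zero, so the
module $M(B)$ of primitives in $\pi_0\Sigma^2B$ is the completion of the
free $\Gamma$-module on $X$. Let $Q(B)$ be the completed module of
indecomposables of $\pi_0B$. The unit map $B\to(\Sigma^2B)^{S^2_+}$
induces an isomorphism of $\Gamma$-modules
\[
   Q(B)\cong\omega\otimes_SM(B).
\]
\end{enumerate}
The last assertion is the double suspension isomorphism between the
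operations on indecomposables and the additive operations
\cite[\S3]{Re2}.

\smallskip
The sources state these results for Lubin--Tate spectra. The general
case follows by descent. Indeed, let
\begin{equation}\label{e-cover}
   A^{[i]}=L_{K(h)}(\LT^{\wedge(i+1)}\wedge A),\qquad
   S^{[i]}=\pi_0A^{[i]} .
\end{equation}
The rings $S^{[i]}$ are complete and regular, and $S^{[\bullet]}/I$ is
the Amitsur complex of the faithfully flat ind-\'etale map
$S/I\to S^{[0]}/I$. Extended powers commute with base change. Each
assertion therefore passes from $\LT$ to $A^{[0]}$, and descends from
there to $A$.

Two operations have names. Let $\Psi\in\Gamma_h$ be evaluation at the
subgroup $G[p]$. It acts on $\pi_0B$ as a ring endomorphism. The quotient
map by $G[p]$ is $[p]$ followed by an isomorphism, so
\begin{equation}\label{e-omega}
   \Psi^*\omega\to\omega\quad\text{is $p$ times an isomorphism.}
\end{equation}
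For a $\Gamma$-module $N$, evaluation at the kernel of Frobenius gives a
Frobenius-semilinear map
\[
   F:N/IN\to N/IN .
\]
We have $F^h=\Psi$ on $N/IN$, and $F=0$ on $\omega/I\omega$.

\subsection{Points}

Call an $\einfty$ ring $\Lambda$ \emph{flat} if $MU_*\Lambda$ is even and
flat over $MU_*$. Even Landweber exact rings are flat. If $\Lambda$ is
flat and $E$ is exact, then $E_0\Lambda$ is a flat $E_0$-algebra. For $A$
as in \S\ref{s-pow} we write
\[
   P(A)=\pi_0L_{K(h)}(A\wedge\Lambda)=(A_0\Lambda)^\wedge_I .
\]

\begin{Definition}
A \emph{point} of $\Lambda$ over $E$ is an $E_0$-algebra map
$x:E_0\Lambda\to E_0$. It is \emph{coherent at height $h$} if the induced
map $P(A)\to\pi_0A$ is $\Gamma$-linear for $A=L_{K(h)}E$. It is
\emph{coherent} if this holds for all $h\ge1$.
\end{Definition}

A map of ring spectra $\Lambda\to E$ induces a point. If the map is
$\hinfty$, the point is coherent, by (P1). Points and their coherence
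are preserved by base change along $\einfty$ maps $E\to E'$ of exact
rings. We write
\[
   X(E';x)\subseteq\Map_{\einfty}(\Lambda,E')
\]
for the union of the components which induce the base change of $x$.

\subsection{Ordinary ring spectra}

\begin{Definition}\label{d-ord}
A flat $\einfty$ ring $\Lambda$ is \emph{ordinary} (at $p$) if
$MU_*\Lambda/I_{n+1}=0$ for some $n$, and if for every $h\ge1$ the
$O$-algebra $P=P(\LT_h)$ has the following properties.
\begin{enumerate}
\item[(O1)] The cotangent complex of $P/\m P$ over $k$ is a finite
projective module in degree zero. The completed module of differentials
$\Omega$ of $P$ over $O$ is then finite projective. Let $d$ be its
(locally constant) rank.
\item[(O2)] The determinant of $d\Psi:\Psi^*\Omega\to\Omega$ is $p^d$
times an isomorphism.
\end{enumerate}
\end{Definition}

For $h=1$, condition (O2) says that $\Psi$ is an ordinary Frobenius lift
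in the sense of Mochizuki \cite{Mo}.

\begin{Theorem}\label{t-main}
Let $\Lambda$ be ordinary, and let $E$ be a $p$-complete exact $\einfty$
ring. Then $\pi_0\Map_{\einfty}(\Lambda,E)$ maps bijectively to the set
of coherent points of $\Lambda$ over $E$.
\end{Theorem}

The proof occupies the next two sections. It uses Lemma~\ref{l-compl} and
Theorem~\ref{t-coh}, which are proved independently in Part~\ref{p-coh}.
For a $\Gamma$-module $N$ we write
\[
   H^m(N)=\Ext^m_\Gamma(S,N).
\]

\section{Lifting at a single height}

\begin{Proposition}\label{p-local}
Let $\Lambda$ be ordinary, let $A$ be a $K(h)$-local exact $\einfty$
ring, and let $x$ be a point over $A$ which is coherent at height $h$.
Then $X(A;x)$ is nonempty and connected. There is a $\Gamma$-module $N$,
finite projective over $S$, such that
\[
   \pi_1X(A;x)\cong H^1(N),\qquad \pi_2X(A;x)\cong H^0(N),
\]
and the higher homotopy groups vanish. The module $N$ and these
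isomorphisms are compatible with base change in $A$.
\end{Proposition}

\begin{proof}
The spectral sequence which we use is that of \cite{Re2,Ba}. We set it
up in the form that we need.

\smallskip\noindent\emph{Step 1: a resolution.}
Let $B=L_{K(h)}(A\wedge\Lambda)$, so that
$\Map_{\einfty}(\Lambda,A)=\Map_A(B,A)$, where $\Map_A$ denotes maps of
$\einfty$ $A$-algebras. Build an augmented simplicial $K(h)$-local
$A$-algebra $B_\bullet\to B$ inductively. To form $B_n$, freely adjoin to
the latching object classes of degree zero which map onto $\pi_0$ of the
matching object. Each $B_n$ is free on classes of degree zero, and by
periodicity $\pi_*B_\bullet\to\pi_*B$ is a resolution. Thus
$\Map_A(B,A)=\Tot\Map_A(B_\bullet,A)$.

Let $x_n$ be the composite $\pi_0B_n\to\pi_0B\xra{x}S$, and let
$b_n:B_n\to A$ agree with $x_n$ on the generators. Since $x$ is
$\Gamma$-linear, (P4b) gives $\pi_0b_n=x_n$. Therefore the components
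$Y^n\subseteq\Map_A(B_n,A)$ of the $b_n$ form a cosimplicial space, and
\[
   X(A;x)=\Tot Y^\bullet .
\]
Each $Y^n$ is a product of components of $\Omega^\infty A$. In particular
it is simply connected and has no odd homotopy.

\smallskip\noindent\emph{Step 2: the homotopy groups of $Y^\bullet$.}
Augment $B_n$ by $b_n$. After translating the generators we are in the
situation of (P4). The simplicial operators respect the augmentations
up to a homotopy, which is unique up to homotopy because $\pi_1Y^n=0$.
Hence $Q_n=Q(B_n)$ and $M_n=M(B_n)$ form simplicial $\Gamma$-modules, and
$Q_\bullet\cong\omega\otimes M_\bullet$.

We have $\Omega^2Y^n=\Map_A(\Sigma^2B_n,A)$. For $j\ge1$, an element of
$\pi_{2j}Y^n$ thus gives a map of augmented algebras
$\Sigma^2B_n\to A^{S^{2j-2}_+}$. Its effect on primitives defines a
natural homomorphism
\begin{equation}\label{e-pi}
   \pi_{2j}Y^n\to\Hom_\Gamma(M_n,\omega^{j-1}).
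\end{equation}
This is an isomorphism, because both sides are the product of one copy
of $\pi_{2j-2}A$ for each generator.

\smallskip\noindent\emph{Step 3: the complex $M_\bullet$.}
The terms of $\pi_0B_\bullet\to P(A)$ are regular, so it remains a
resolution modulo $I$. By (P4a), $Q_\bullet/I$ computes the pull-back
along $x$ of the cotangent complex of $P(A)/I$ over $S/I$. This
cotangent complex is a finite projective module in degree zero, by (O1)
and faithfully flat descent from $A^{[0]}$. By \S\ref{s-completion},
$Q_\bullet$ is a resolution of a finite projective $S$-module $Q$, namely
the pull-back along $x$ of the completed differentials of $P(A)$. So
$M_\bullet$ is a resolution of a $\Gamma$-module $M$, finite projective
over $S$, with $Q\cong\omega\otimes M$.

By Lemma~\ref{l-compl}, the completed free modules $M_n$ have no higher
$\Ext_\Gamma$ into complete modules. Thus \eqref{e-pi} gives
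\[
   \pi^m\pi_{2j}Y^\bullet\cong\Ext^m_\Gamma(M,\omega^{j-1}).
\]

\smallskip\noindent\emph{Step 4: $M$ is dualizable.}
We claim that $\Psi^*M\to M$ is an isomorphism. This may be checked over
$A^{[0]}$. There (O2) says that the determinant of $\Psi$ on $Q$ is $p^d$
times an isomorphism. By \eqref{e-omega} it is also, up to an
isomorphism, $p^d$ times the determinant of $\Psi$ on $M$. The claim
follows because the base is torsion-free.

Since $F^h=\Psi$ modulo $I$, the linearization of $F$ on $M/IM$ is an
isomorphism. By (P2) and Nakayama's lemma, all the structure maps
$t_r^*M\to\OO_r\otimes_SM$ are isomorphisms. Their inverse transposes
make $N=\Hom_S(M,S)$ into a $\Gamma$-module dual to $M$. The functors
$M\otimes-$ and $N\otimes-$ are exact and adjoint, so
\[
   \pi^m\pi_{2j}Y^\bullet\cong H^m(N\otimes\omega^{j-1}).
\]

\smallskip\noindent\emph{Step 5: conclusion.}
If $j\ge2$ then $F=0$ on $(N\otimes\omega^{j-1})/I$, so these groups all
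vanish by Theorem~\ref{t-coh}. If $j=1$ they vanish for $m\ge2$, by the
same theorem. The only groups $\pi^m\pi_iY^\bullet$ with $i\geq1$ that
remain are $\pi^0\pi_2=H^0(N)$ and $\pi^1\pi_2=H^1(N)$. The obstructions
to finding a point of $\Tot Y^\bullet$ lie in the groups
$\pi^{i+1}\pi_i$, and those to connecting two points lie in the groups
$\pi^i\pi_i$ \cite{Bo}. They vanish, and the homotopy spectral sequence
collapses to give the stated groups.

Finally, a resolution $B_\bullet$ remains one after base change in $A$,
because $P(A)/I$ and the rings $\pi_0B_n/I$ are flat over $S/I$. This
gives the naturality.
\end{proof}

\section{Assembling the heights}

\subsection{An Artin--Schreier lemma}

\begin{Lemma}\label{l-AS}
Let $R$ be an $\F_p$-algebra, let $v\in R$, and let $\hat R$ be the
$v$-adic completion. Let $V$ be a finitely generated $R[1/v]$-module with
a Frobenius-semilinear endomorphism $F$, and put
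$V'=V\otimes_{R[1/v]}\hat R[1/v]$. Then
\[
   V/(F-1)V\to V'/(F-1)V'
\]
is surjective.
\end{Lemma}

\begin{proof}
Choose generators $e_1,\dots,e_a$ of $V$, and write
$Fe_i=\sum_jc_{ji}e_j$ with $c_{ji}\in v^{-b}R$. Lift $F$ to the
endomorphism $\tilde F$ of $\hat R[1/v]^a$ given by
$(\tilde Fy)_j=\sum_ic_{ji}y_i^p$. For $c>b$ it carries $v^c\hat R^a$
into $v^{c+1}\hat R^a$. So for $z\in v^c\hat R^a$ the series
$y=\sum_{i\ge0}\tilde F^iz$ converges, and $(1-\tilde F)y=z$. The lemma
follows, because $\hat R[1/v]$ is the sum of the images of $R[1/v]$ and
$v^c\hat R$.
\end{proof}

\subsection{Proof of Theorem \ref{t-main}}\label{s-proof}

Let $x$ be a coherent point. We must show that $X(E;x)$ is nonempty and
connected.

Let $E^{(h)}$ be the completion of $E$ at $I_h$. It is an exact $\einfty$
ring, with $\pi_0E^{(h)}=(E_0)^\wedge_{I_h}$. We have $E^{(1)}=E$. The
existence of $x$ forces $E_0/I_{n+1}=0$, so $E^{(n+1)}=0$. We show by
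descending induction on $h$ that $X(E^{(h)};x)$ is nonempty and
connected.

Fracture along $v_h$ gives a pull-back square of exact $\einfty$ rings
\begin{equation}\label{e-frac}
\begin{CD}
E^{(h)} @>>> E^{(h+1)}\\
@VVV @VVV\\
A=L_{K(h)}E @>>> A'=L_{K(h)}E^{(h+1)} .
\end{CD}
\end{equation}
Since $\pi_1A'=0$, the ring $\pi_0E^{(h)}$ injects into
$\pi_0A\times\pi_0E^{(h+1)}$. A map $\Lambda\to E^{(h)}$ therefore
induces $x$ if and only if both of its projections do, and
\[
   X(E^{(h)};x)\simeq X(A;x)\times_{X(A';x)}X(E^{(h+1)};x).
\]
The three spaces on the right are nonempty and connected, by
Proposition~\ref{p-local} and induction. So the pull-back is nonempty. It
is connected provided that
\[
   H^1(N)\cong\pi_1X(A;x)\to\pi_1X(A';x)\cong H^1(N')
\]
is surjective, where $N'=N\otimes_{\pi_0A}\pi_0A'$.

These groups are derived $p$-complete, so surjectivity may be checked
modulo $p$. By Theorem~\ref{t-coh}, the reduction is the map from the
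cokernel of $F-1$ on $N/IN$ to its cokernel on $N'/IN'$. With
$R=E_0/I_h$ and $v=v_h$ we have
\begin{equation}\label{e-red}
   \pi_0A/I=R[1/v],\qquad \pi_0A'/I=\hat R[1/v].
\end{equation}
Lemma~\ref{l-AS} completes the proof. \qed

\subsection{Automatic coherence}

\begin{Proposition}\label{p-auto}
Let $\Lambda$ be ordinary, with $MU_*\Lambda/I_{n+1}=0$, and suppose that
$d=0$ at height $n$. Let $E$ be $p$-complete and exact.
\begin{enumerate}
\item Every point over $E$ is coherent at height $n$.
\item If $E_0/I_h$ is $v_h$-adically separated for $1\le h<n$, then every
point over $E$ is coherent.
\end{enumerate}
\end{Proposition}

\begin{proof}
Coherence at a given height is the equality of the ring homomorphisms
$t_r\circ x$ and $(1\otimes x)\circ t_r$ from $P(A)$ to $\OO_r$, for all
$r$. They agree on $S$. By (P2) they agree modulo the kernel of
$\OO_r\to S/I$, and $\OO_r$ is separated for the topology defined by this
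kernel. At height $n$, each $P(A)/I^a$ is formally unramified over
$S/I^a$. This gives (1).

For (2), suppose that $x$ is coherent at all heights greater than $h$,
where $h<n$. The induction of \S\ref{s-proof} produces an $\einfty$ map
$\Lambda\to E^{(h+1)}$ inducing $x$. So the two homomorphisms agree after
base change to the ring $A'$ of \eqref{e-frac}. By \eqref{e-red} and the
hypothesis, $\pi_0A\to\pi_0A'$ is injective modulo $I$. Both rings are
complete and regular, so the map is injective. It remains so after
tensoring with the projective module $\OO_r$. Thus $x$ is coherent at
height $h$.
\end{proof}

\part{Cohomology of isogenies}\label{p-coh}

\section{The cochain complex}

Let $A$, $S$ and $\Gamma$ be as in \S\ref{s-pow}. The bar resolution shows
that $H^*(N)$ is the cohomology of a complex
\[
   C^m(N)=\prod_{r_1,\dots,r_m}\OO_{r_1,\dots,r_m}\otimes_SN .
\]
Here $\OO_{r_1,\dots,r_m}$ is the finite projective $S$-algebra
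classifying chains of subgroups of $G$ whose successive quotients have
orders $p^{r_1},\dots,p^{r_m}$. If $N$ is complete, the groups $H^m(N)$
are derived $p$-complete. The rings $\OO_{r_1,\dots,r_m}$ commute with
base change, so $C^*(N)$ is unchanged by restriction of scalars along a
map of $K(h)$-local exact $\einfty$ rings.

Evaluating a $1$-cochain at the kernel of Frobenius gives a natural map
of complexes
\begin{equation}\label{e-rho}
   \rho:C^*(N/p)\longrightarrow\bigl[\,N/IN\xra{F-1}N/IN\,\bigr],
\end{equation}
where the target lies in degrees $0$ and $1$.

\begin{Theorem}\label{t-coh}
Let $N$ be a $\Gamma$-module which is finite projective over $S$. Then
$\rho$ is a quasi-isomorphism. Consequently:
\begin{enumerate}
\item $H^m(N)=0$ for $m\ge2$;
\item $H^1(N)/p\cong\coker(F-1:N/IN\to N/IN)$, naturally in $A$ and $N$;
\item if $F=0$ on $N/IN$, then $H^m(N)=0$ for all $m$.
\end{enumerate}
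\end{Theorem}

The proof is given in \S\ref{s-descent}. We need to know that $\Ext$ into
a complete module is insensitive to completing the source.

\begin{Lemma}\label{l-compl}
Let $L\to L'$ be a map of regular $\Gamma$-modules which is an
isomorphism modulo $I$, and let $N$ be a complete $\Gamma$-module. Then
$\RHom_\Gamma(L',N)\to\RHom_\Gamma(L,N)$ is an equivalence.
\end{Lemma}

\begin{proof}
Let $V$ be a complete $S$-module. The coinduced $\Gamma$-module
$\Hom_S(\Gamma,V)$ is $\prod_r\OO_r\otimes_SV$, with $S$ acting on the
$r$th factor through $t_r$. By (P2), $t_r(I)$ is nilpotent modulo
$I\OO_r$, so this module is again complete. Hence the cobar resolution of
$N$ consists of modules of this form, and we may assume that
$N=\Hom_S(\Gamma,V)$. Since $\Gamma$ is projective as a left $S$-module,
$\RHom_\Gamma(-,N)=\RHom_S(-,V)$. The cone of $L\to L'$ has vanishing
derived reduction modulo $I$, so it has no maps to shifts of $V$.
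\end{proof}

\section{Lubin--Tate groups}

In this section $A=\LT$, so that $S=O$. We use Drinfel'd's rigidity lemma
\cite[Lemma 1.1.3]{Ka}. For $p$-divisible groups over an Artin local ring
of residue characteristic $p$, it says that a homomorphism is determined
by its reduction to the residue field, and that every homomorphism of
the reductions lifts after multiplication by a power of $p$.

\subsection{The ring $\Gamma/(\Psi-1)$}

On any deformation of $G_0$, the isogeny $[p]$ lifts the $h$th power of
Frobenius. So $\Psi$ acts as the identity on $O$. Since $[p]$ commutes
with every isogeny, $\Psi$ is central in $\Gamma$. Multiplication by
$\Psi$ is the map $\Gamma_r\to\Gamma_{r+h}$ dual to the map of schemes
$H\mapsto[p]^{-1}H$. The latter is a finite monomorphism, and so a closed
immersion. Thus multiplication by $\Psi$ is a split injection of left
$O$-modules, and
\[
   D=\Gamma/(\Psi-1)=\bigoplus_{i=0}^{h-1}\colim_j\Gamma_{i+hj}
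\]
is a free left $O$-module.

Let $\End(O)$ be the ring of continuous $\Z_p$-linear endomorphisms of
$O$. The action of $\Gamma$ on $O$ gives a ring homomorphism
$D\to\End(O)$. Choose a $\Z_p$-basis $\{w_a\}$ of $W(k)$. The elements
$w_au^\beta$, where $u^\beta$ runs over the monomials, form a topological
basis of $O$. Let $U$ be the $\Z_p$-span of the dual functionals
$O\to\Z_p$. Then $\End(O)$ is the $\m$-adic completion of its free left
$O$-submodule $O\otimes_{\Z_p}U$. In particular $\End(O)$ is regular, and
\[
   \End(O)/\m\End(O)=\Hom^{\mathrm{cts}}_{\Z_p}(O,k).
\]

The next lemma is closely related to the cofreeness of the Lubin--Tate
ring, proved by Burklund, Schlank and Yuan \cite{BSY} and again by Rezk
\cite{Re3}.

\begin{Lemma}\label{l-dense}
The map $D\to\End(O)$ is an isomorphism modulo $\m$.
\end{Lemma}

\begin{proof}
The ring $\bar\OO_r=\OO_r/\m\OO_r$ is the Artin local $k$-algebra
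classifying subgroups of order $p^r$ of the constant deformation $G_0$.
On $\Gamma_r/\m\Gamma_r=\Hom_k(\bar\OO_r,k)$, our map is composition with
\[
   \bar t_r:O\to\bar\OO_r .
\]
This homomorphism is $\phi^r$-semilinear, where $\phi$ is the Frobenius
of $k$. The group $\Hom^{\mathrm{cts}}_{\Z_p}(O,k)$ is the direct sum, over
$0\le i<h$, of its subgroups of $\phi^i$-semilinear functionals. It
therefore suffices to prove two things: that each $\bar t_r$ is
surjective, and that for any $i$ and $a$ the projection
$O\to O/(p,\m^a)$ factors through $\bar t_{i+hj}$ for large $j$.

On points with values in an Artin local $k$-algebra, $\bar t_r$ sends a
subgroup $H$ to the deformation $G_0/H$. Suppose that $H$ and $H'$ give
the same deformation $G'$. They are then the kernels of two isogenies
$G_0\to G'$ with the same reduction, so $H=H'$ by rigidity. Thus
$\bar t_r$ is injective on tangent spaces, and hence surjective.

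Now let $R=O/(p,\m^a)$, with the $k$-algebra structure for which $O\to R$
is $\phi^i$-semilinear. Let $G'$ be the universal deformation over $R$.
The $i$th power of Frobenius is a map from $G_0$ to the special fiber of
$G'$. For large $j$, its product with $p^j$ lifts to a homomorphism
$G_0\to G'$ over $R$. This homomorphism lifts the $(i+hj)$th power of
Frobenius, so it is an isogeny of degree $p^{i+hj}$. Its kernel is
classified by a map $\bar\OO_{i+hj}\to R$ whose composite with
$\bar t_{i+hj}$ is the projection.
\end{proof}

\subsection{Comparison with the Artin--Schreier complex}

\begin{Proposition}\label{p-LT}
If $A=\LT$, then $\rho$ is a quasi-isomorphism for every complete regular
$\Gamma$-module $N$.
\end{Proposition}

\begin{proof}
Put $N_1=N/p$ and $\bar N=N/\m N$. The central element $\Psi-1$ is not a
zero divisor in the graded ring $\Gamma$, so
\[
   \RHom_\Gamma(D,N_1)\simeq\bigl[\,N_1\xra{\Psi-1}N_1\,\bigr].
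\]
By Lemmas~\ref{l-compl} and~\ref{l-dense}, both of the maps
\[
   D\longrightarrow\End(O)\longleftarrow O\otimes_{\Z_p}U
\]
become equivalences on applying $\RHom_\Gamma(-,N_1)$. The functionals in
$U$ take values in $\Z_p$, so $\Gamma$ acts on $O\otimes_{\Z_p}U$ through
the first factor. This module is therefore a direct sum of copies of the
unit module $O$, and we obtain
\begin{equation}\label{e-series}
   H^m\bigl[\,N_1\xra{\Psi-1}N_1\,\bigr]\cong\Hom_{\Z_p}(U,H^m(N_1))
   =\bigl(k\otimes_{\F_p}H^m(N_1)\bigr)\psb{u_1,\dots,u_{h-1}} .
\end{equation}
Right multiplication by $W(k)[u_1,\dots,u_{h-1}]$ acts compatibly on $D$,
$\End(O)$ and $O\otimes U$, so \eqref{e-series} is linear over this ring.
Evaluation at $1$ maps all three modules to $O$. Hence the map from
$H^m(N_1)$ to the left side of \eqref{e-series}, which evaluates cochains
at $\Psi$, is the inclusion of the constants on the right side.

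The sequence $u_1,\dots,u_{h-1}$ is regular on $N_1$ and on the right side
of \eqref{e-series}. Dividing by it therefore commutes with taking
cohomology, and evaluation at $\Psi$ gives
\begin{equation}\label{e-Fh}
   k\otimes_{\F_p}H^m(N_1)\cong H^m\bigl[\,\bar N\xra{F^h-1}\bar N\,\bigr].
\end{equation}

It remains to replace $F^h$ by $F$. By the cocycle identity, the value
of a $1$-cocycle at $\Psi$ is obtained modulo $\m$ by applying
$1+F+\dots+F^{h-1}$ to its value at the kernel of Frobenius. So
\eqref{e-Fh} is the composite of $k\otimes H^m(\rho)$ with the map
\[
   k\otimes_{\F_p}H^m\bigl[\,\bar N\xra{F-1}\bar N\,\bigr]\to
   H^m\bigl[\,\bar N\xra{F^h-1}\bar N\,\bigr]
\]
induced by $1$ in degree zero and $1+F+\dots+F^{h-1}$ in degree one. The
two complexes compute $\Ext$ into $\bar N$, over the twisted polynomial
ring $k[F]$, from $k[F]/k[F](F-1)=k$ and from
$k[F]/(F^h-1)=\End_{\F_p}(k)$. The second module is
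$k\otimes_{\F_p}\Hom_{\F_p}(k,\F_p)$, with $k[F]$ acting on the first
factor. So this map is an isomorphism, and hence so is $H^m(\rho)$.
\end{proof}

\section{Descent}\label{s-descent}

\begin{proof}[Proof of Theorem~\ref{t-coh}]
With the notation of \eqref{e-cover}, put $N^{[i]}=N\otimes_SS^{[i]}$. The
augmented complex $S\to S^{[\bullet]}$ consists of complete regular
modules, and it is exact modulo $I$. It is therefore exact, and remains
so modulo $p$. Exactness is preserved by products, and by tensoring with
finite projective modules. So each term in the source and target of
\eqref{e-rho} is resolved by the corresponding terms for the
$N^{[i]}$.

By naturality, it suffices to show that $\rho$ is a quasi-isomorphism for
each $N^{[i]}$. Restricting scalars along one of the maps
$\LT\to A^{[i]}$ changes neither side of \eqref{e-rho}, so this is
Proposition~\ref{p-LT}.

The three consequences follow from the exact sequences
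\[
   0\to H^m(N)/p\to H^m(N/p)\to H^{m+1}(N)[p]\to0,
\]
since a derived $p$-complete group which vanishes modulo $p$ is zero.
\end{proof}

\part{$p$-divisible groups}\label{p-pdiv}

\section{The Jacobian of $\Psi$}

The following calculation is in the spirit of the Gross--Hopkins formula
for the canonical bundle of Lubin--Tate space \cite{GrH}.

\begin{Lemma}\label{l-KS}
Let $T$ be a torsion-free $p$-complete ring such that $T/p$ locally has a
finite $p$-basis, and let $\Omega_T$ be its $p$-completed module of
differentials. Let $\GG$ be a one-dimensional $p$-divisible group of
height $n$ over $T$ whose Kodaira--Spencer map is an isomorphism. Suppose
that $\GG$ is an extension of an \'etale group by a group $\GG^0$ of
height $h$, and that $\Psi$ is an endomorphism of $T$ with
\[
   \Psi^*\GG\cong\GG/\GG^0[p].
\]
Then the determinant of $d\Psi:\Psi^*\Omega_T\to\Omega_T$ is $p^{n-h}$
times an isomorphism.
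\end{Lemma}

\begin{proof}
Let $\mathbb{D}$ be the value on $T$ of the Dieudonn\'e crystal of $\GG$
\cite{Me}. It has rank $n$, a connection, and a Hodge filtration
$\omega\subset\mathbb{D}$ of rank one. In local bases the
Kodaira--Spencer map $\omega\to(\mathbb{D}/\omega)\otimes\Omega_T$ is an
invertible square matrix $\Theta$ of size $n-1$.

The isogeny $\GG\to\Psi^*\GG$ induces a horizontal, filtered map
$\Psi^*\mathbb{D}\to\mathbb{D}$. Let it be given by a scalar $a$ on
$\omega$ and by a matrix $\beta$ on $\mathbb{D}/\omega$. The isogeny is
$p$ times an isomorphism on $\GG^0$, and an isomorphism on the \'etale
quotient. So up to units we have $a=p$ and $a\det\beta=p^h$.

If $J$ is the matrix of $d\Psi$, horizontality gives
$a\Theta=\beta\,\Psi(\Theta)\,J^{\mathrm t}$. Taking determinants, we find
that $p^{n-1}=p^{h-1}\det J$ up to a unit.
\end{proof}

\section{Ring spectra of Lurie type}

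Let $\GG_\kappa$ be a one-dimensional $p$-divisible group over a perfect
field $\kappa$ of characteristic $p$. Lurie \cite[\S6]{Lu} constructs an
even periodic $\einfty$ ring, the \emph{oriented deformation ring},
functorially in the pair $(\kappa,\GG_\kappa)$. Its $\pi_0$ is the
universal deformation ring of $\GG_\kappa$, and its formal group is the
identity component of the universal deformation. When $\GG_\kappa$ is
connected it is the Lubin--Tate spectrum.

\begin{Definition}\label{d-lurie}
An even, weakly periodic $\einfty$ ring $\Lambda$ is \emph{of Lurie type},
of height $n$, if
\begin{enumerate}
\item $\pi_0\Lambda$ is Noetherian and $p$-complete, and the Frobenius of
$\pi_0\Lambda/p$ is finite; and
\item the completion of $\Lambda$ at each maximal ideal is the oriented
deformation ring of a one-dimensional $p$-divisible group of height $n$
over a perfect field.
\end{enumerate}
\end{Definition}

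\begin{Proposition}\label{p-lurie}
An $\einfty$ ring of Lurie type of height $n$ is ordinary, with $d=n-h$ at
height $h$.
\end{Proposition}

\begin{proof}
Let $R=\pi_0\Lambda$. Looking at the completions of $R$, we see that
$\Lambda$ is Landweber exact, that $R/I_{n+1}=0$, and that $R/I_h$ is a
regular ring. As its Frobenius is finite, the cotangent complex of
$R/I_h$ over $\F_p$ is a projective module of rank $n-h$ in degree zero.
The ring $P/\m P$ classifies isomorphisms between $G_0$ and the formal
group of $\Lambda$, so it is ind-\'etale over $v_h^{-1}R/I_h$. This proves
(O1).

Consider the maps $\Lambda\to\Lambda'$ obtained by completing at a
maximal ideal and extending the residue field to its algebraic closure.
The induced maps $P/\m\to P'/\m$ are jointly faithfully flat and identify
the modules of differentials. Hence $P/p^d\to\prod P'/p^d$ is injective,
units are detected in the $P'$, and (O2) may be checked on the
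$\Lambda'$. So we may assume that $\Lambda$ is the oriented deformation
ring of
\[
   G_\kappa\oplus(\Q_p/\Z_p)^e,
\]
where $\kappa$ is algebraically closed, $G_\kappa$ is connected of height
$j\ge h$, and $n=j+e$.

Let $T=\pi_0L_{K(h)}\Lambda$. The map $T\to P$ commutes with $\Psi$, and
is ind-\'etale modulo each power of $I$. The sequence of differentials
\[
   0\to P\otimes_O\Omega_O\to P\otimes_T\Omega_T\to\Omega\to0
\]
is exact, its terms being projective of ranks $h-1$, $n-1$ and $n-h$.
Since $\Psi$ is the identity on $O$, it suffices to show that the Jacobian
of $\Psi$ on $\Omega_T$ is $p^{n-h}$ times a unit.

\smallskip\noindent\emph{The case $e=0$.}
Here $\Lambda$ is a Lubin--Tate spectrum. Let $\GG$ be the $p$-divisible
group of its formal group. Over $T$ its identity component $\GG^0$ is the
formal group of $L_{K(h)}\Lambda$. By naturality of the total power
operation, the restriction of $\Psi$ to $R$ is the composite of
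$t_h:R\to\OO_h$ with the map $\OO_h\to T$ classifying $\GG^0[p]$; here
$\OO_h$ is formed for $\Lambda$. By (P1), $\Psi^*\GG\cong\GG/\GG^0[p]$
over $T$. The Kodaira--Spencer map of a universal deformation is an
isomorphism, and $\Omega_T=T\otimes_R\Omega_R$. So Lemma~\ref{l-KS}
applies.

\smallskip\noindent\emph{The general case.}
Let $\Lambda_0$ be the Lubin--Tate spectrum of $G_\kappa$, with coefficient
ring $R_0$ and formal group $G$. By Serre--Tate theory,
$R=R_0\psb{x_1,\dots,x_e}$ is the ring of functions on $G^e$. The group
$\Z_p^\times$ of scalar automorphisms of $(\Q_p/\Z_p)^e$ acts on $G^e$
through the multiplications $[a]$. By \cite[Theorem 5.0.2]{Lu}, $\Lambda$
is an $\einfty$ $\Lambda_0$-algebra in an essentially unique way
compatible with $G$, so each $[a]$ is induced by an automorphism of
$\Lambda_0$-algebras.

Now form $\OO_r$ for $\Lambda_0$. The homomorphism
$t_r:R\to\OO_r\otimes_{R_0}R$ is a map of formal schemes
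\[
   \tau:G^e\to(t_r^*G)^e
\]
over $\OO_r$. It commutes with each $[a]$, and by (P2) it lifts the $r$th
power of Frobenius. The point $\tau(0)$ is fixed by each $[a]$, so
$\tau-\tau(0)$ has the same two properties and preserves the origin. In
logarithmic coordinates over $\OO_r\otimes\Q$, a power series which
commutes with the scalars $\Z_p^\times$ is linear. Thus $\tau-\tau(0)$ is
a homomorphism. By rigidity it is the product of $e$ copies of the
universal isogeny $f:G\to t_r^*G$. It follows that the Jacobian of $t_r$
in the variables $x_i$ is $f'(0)^e$ times a unit.

As before, $\Psi$ is obtained from $t_h$ by specializing to the subgroup
$\GG^0[p]$. This sends $f'(0)$ to $p$ times a unit, by \eqref{e-omega}.
Since $\Psi$ preserves $\pi_0L_{K(h)}\Lambda_0$, its Jacobian matrix is
block triangular. Up to units, the blocks have determinants $p^{j-h}$, by
the first case, and $p^e$. The product is $p^{n-h}$.
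\end{proof}

\begin{Theorem}\label{t-lurie-main}
Let $\Lambda$ be of Lurie type of height $n$, and let $E$ be a
$p$-complete exact $\einfty$ ring. Every $\hinfty$ map $\Lambda\to E$
refines to an $\einfty$ map, uniquely up to homotopy. If $E_0/I_h$ is
$v_h$-adically separated for $1\le h<n$, the same is true of every map of
ring spectra $\Lambda\to E$.
\end{Theorem}

\begin{proof}
The spectrum $\Lambda$ is Landweber exact, and so is evenly generated in
the sense of \cite[\S2.1]{HS}. There are therefore no phantom maps
$\Lambda\to E$, and $[\Lambda,E]\to\Hom_{E_0}(E_0\Lambda,E_0)$ is
injective. Thus a map of ring spectra is determined by the point which it
induces. This point is coherent if the map is $\hinfty$, or, by
Proposition~\ref{p-auto}, if the separation hypothesis holds. The result
follows from Proposition~\ref{p-lurie} and Theorem~\ref{t-main}.
\end{proof}

\begin{Corollary}
An even periodic $\einfty$ ring of Lurie type is determined up to
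equivalence by its underlying $\hinfty$ ring. If it satisfies the
separation hypothesis of Theorem~\ref{t-lurie-main}, it is determined by
its underlying homotopy commutative ring spectrum. \qed
\end{Corollary}

\part{The sigma orientation}\label{p-sigma}

\section{Maps out of $\TMF$}

As in \cite{AHS04}, an \emph{elliptic spectrum} $(E,C,t)$ consists of an
even periodic ring spectrum $E$, a smooth elliptic curve $C$ over $E_0$,
and an isomorphism $t:G_E\cong\widehat C$. We use three facts about
$\TMF$.

\smallskip\noindent
(T1) The ring $\TMF$ is flat, and the $E_0$-algebra $E_0\TMF$ classifies
pairs $(C,t)$ \cite{Ma}. Thus a point of $\TMF$ over $E$ is the structure
of an elliptic spectrum on $E$.

\smallskip\noindent
(T2) At height one, $P(\LT_1)$ is Katz's ring of $p$-adic modular
functions, and $\Psi$ carries the universal pair $(C,t)$ to its quotient
by the canonical subgroup $\widehat C[p]$ \cite{Be}. By base change and
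descent as in \S\ref{s-pow}, the same description of $\Psi$ holds on $P(A)$
for every $K(1)$-local exact $A$.

\smallskip\noindent
(T3) There is an $\einfty$ map $\moeight\to\TMF$ which induces the Witten
genus \cite{AHR}.

\begin{Proposition}\label{p-tmf}
The ring $\TMF$ is ordinary at every prime, with $d=0$ at height two. If
$E$ is an exact $\einfty$ ring, then $\pi_0\Map_{\einfty}(\TMF,E)$ maps
bijectively to the set of pairs $(C,t)$ which are coherent at every prime.
\end{Proposition}

\begin{proof}
The supersingular locus of the moduli stack is reduced, so at height two
$P/\m P$ is ind-\'etale over $k$. At height one $P/p$ is the ring of
functions on the Igusa tower, which is ind-\'etale over a smooth curve.
Condition (O2) follows from (T2) and Lemma~\ref{l-KS}, applied to
$C[p^\infty]$ with $n=2$ and $h=1$. At greater heights $P=0$.

Let $x$ be a point which is coherent at every prime, and put
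$\hat E=\prod_pE^\wedge_p$. The arithmetic square gives
\[
   X(E;x)\simeq X(E_\Q;x)\times_{X(\hat E_\Q;x)}\prod_pX(E^\wedge_p;x).
\]
The spaces $X(E^\wedge_p;x)$ are nonempty and connected by
Theorem~\ref{t-main}. Since $\pi_*\TMF_\Q=\Q[c_4,c_6,\Delta^{-1}]$, the
ring $\TMF_\Q$ is a localization of the free rational $\einfty$ ring on
classes of degrees $8$ and $12$. So for a rational exact ring $E'$, the
space $X(E';x)$ is a component of
$\Omega^{\infty+8}E'\times\Omega^{\infty+12}E'$, and is simply connected.
It follows that $X(E;x)$ is nonempty and connected.
\end{proof}

\section{The sigma orientation}

\begin{Theorem}\label{t-sigma}
Let $(E,C,t)$ be an elliptic spectrum in which $E$ is an exact $\einfty$
ring. The following are equivalent.
\begin{enumerate}
\item The map $\sigma(E,C,t):\musix\to E$ is $\hinfty$.
\item For each prime $p$, the isomorphism
$\widehat C/\widehat C[p]\cong\Psi^*\widehat C$ over $\pi_0L_{K(1)}E$ given
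by the power operation extends to an isomorphism of elliptic curves
$C/\widehat C[p]\cong\Psi^*C$.
\item There is an $\einfty$ map $\TMF\to E$ inducing the point $(C,t)$.
\item The map $\sigma(E,C,t)$ is homotopic to the restriction of an
$\einfty$ map $\moeight\to E$.
\end{enumerate}
The map in \textup{(3)} is unique up to homotopy. The conditions hold
whenever $E_0/p$ is $v_1$-adically separated for every $p$.
\end{Theorem}

\begin{proof}
Let $x$ be the point $(C,t)$. By (T2), condition (2) says that $x$ is
coherent at height one at every prime. Coherence at height two is
automatic, by Proposition~\ref{p-auto}(1). So Proposition~\ref{p-tmf}
gives the equivalence of (2) and (3), and the uniqueness. The last
sentence follows from Proposition~\ref{p-auto}(2).

Let $w:\musix\to\moeight\to\TMF$ be the $\einfty$ map provided by (T3).
The composite
\begin{equation}\label{e-w}
   E_0\musix\xra{w_*}E_0\TMF\xra{x}E_0
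\end{equation}
is the homomorphism induced by $\sigma(E,C,t)$. Indeed $E_0$ is
torsion-free, and rationally both homomorphisms are given by the
Weierstrass sigma function of $C$ \cite{AHS01}. Since $\musix$ has even
cells, a map $\musix\to E$ is determined by the homomorphism which it
induces. So (3) implies (4). Clearly (4) implies (1).

Suppose that (1) holds. Fix $p$ and $h$, and let $A=L_{K(h)}E$. Both $w$
and $\sigma(E,C,t)$ commute with total power operations. By \eqref{e-w},
the ring homomorphisms
\[
   t_r\circ x,\ (1\otimes x)\circ t_r:\ P(A)\to\OO_r
\]
therefore agree on the image of $A_0\musix$. Rationally, the image of $w$
in homotopy contains $c_4$ and $c_6$. So $A_0\TMF\otimes\Q$ is obtained
from the image of $A_0\musix\otimes\Q$ by inverting $\Delta$. As $\OO_r$ is
torsion-free, the two homomorphisms agree on $A_0\TMF$, and by continuity
they agree on $P(A)$. Thus $x$ is coherent at every prime, and
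Proposition~\ref{p-tmf} gives (3).
\end{proof}

In particular, an $\hinfty$ elliptic spectrum in the sense of \cite{AHS04}
whose $\hinfty$ structure underlies an exact $\einfty$ ring is a
$\TMF$-algebra, since its sigma orientation is shown there to be
$\hinfty$. The universal deformation of a supersingular curve is the basic
case in which the separation hypothesis holds. Without that hypothesis the
conditions are a real constraint.

\begin{Example}
Let $\kappa$ be a perfect field of characteristic $p$, let $C$ be an
elliptic curve over $W(\kappa)$ with ordinary reduction, and let $E$ be the
Lubin--Tate spectrum of the formal group of the reduction. Then $\Psi$ is
the Frobenius of $W(\kappa)$, and condition (2) says that the Frobenius
isogeny of the reduction lifts to $C$. So the sigma orientation is
$\hinfty$ if and only if $C$ is the Serre--Tate canonical lift.
\end{Example}

\end{document}
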